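\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lm}{Lemma}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{theorem}[lm]{Theorem}
\newtheorem{cy}[lm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\up}{\mathord{\uparrow}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\per}{per}

\begin{document}

\title{Sublinear separability in limit groups and special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that in a group which virtually embeds in a right-angled Artin group, every non-trivial element of length $n$ lies outside a subgroup of index $O(n^{1-\delta})$, where $\delta>0$ depends only on the group. This applies to all limit groups, Coxeter groups and finite-volume hyperbolic $3$-manifold groups. We also show that a bound of this form holds for separating an element from any convex-cocompact subgroup of a compact special group. These results improve the linear bounds of Bou-Rabee--Hagen--Patel and Hagen--Patel by a power of $n$.
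\end{abstract}

\section{Introduction}

A subgroup $H$ of a finitely generated group $G$ is \emph{separable} if every $g\in G-H$ lies outside some finite-index subgroup containing $H$. Let $D_{G,H}(n)$ be the least $m$ such that index at most $m$ suffices for all $g\in G-H$ of length at most $n$, and write $D_G$ when $H$ is trivial. Wilton \cite{Wilton} proved that finitely generated subgroups of limit groups are separable. Brown and Kharlampovich \cite{BK} separate them in finite quotients of polynomial order, and state that $D_{G,H}$ is at most linear. Linear bounds are also known for right-angled Artin groups \cite{BHP} and for convex-cocompact subgroups of special groups \cite{HP}. They come from completing a space which carries $g$ to a finite cover, at the price of a bounded number of sheets for each letter of $g$. We show that this price can be lowered by a power of the length.

\begin{theorem}\label{th1}
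Let $A$ be a right-angled Artin group with finite standard generating set $V$. There are $C,\delta>0$ such that, for every $S\subseteq V$ and every $g\in A-\gen{S}$, some subgroup of index at most $C|g|^{1-\delta}$ contains $\gen S$ and does not contain $g$.
\end{theorem}

We call a compact connected cube complex $X$ \emph{special} if it admits a local isometry to a Salvetti complex \cite{HW}. A subgroup of $\pi_1X$ is \emph{convex-cocompact} if it is the image of $\pi_1Z$ for a based local isometry $Z\to X$ with $Z$ compact and connected.

\begin{theorem}\label{th2}
Let $G$ be the fundamental group of a compact special cube complex, and let $H\le G$ be convex-cocompact. Then $D_{G,H}(n)\le Cn^{1-\delta}$ for some $C,\delta>0$.
\end{theorem}

\begin{cy}\label{co1}
If a finitely generated group $G$ virtually embeds in a right-angled Artin group, then $D_G(n)\le Cn^{1-\delta}$ for some $C,\delta>0$. This holds for limit groups, finitely generated Coxeter groups, cocompactly cubulated hyperbolic groups, and fundamental groups of finite-volume hyperbolic $3$-manifolds.
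\end{cy}

For instance, in a closed hyperbolic $3$-manifold, every closed geodesic of length $\ell$ has a non-closed lift to a cover of degree $O(\ell^{1-\delta})$.

\begin{cy}\label{co2}
Let $G$ be a virtually compact special hyperbolic group. It has a finite-index subgroup $G_0$ such that every quasiconvex $H\le G_0$ satisfies $D_{G,H}(n)\le Cn^{1-\delta}$ for some $C,\delta>0$. If $G$ is a hyperbolic limit group, this covers all finitely generated $H\le G_0$. If $G$ is the group of a closed orientable hyperbolic surface, one can take $G_0=G$.
\end{cy}

Our exponents are very small, and we do not try to optimize them. In Theorem \ref{th2} and Corollary \ref{co2} they depend on $H$. We prove no sublinear bound for subgroups of a virtually special group which lie in no special subgroup of finite index. The order of the separating finite quotient, studied in \cite{LMP,BK}, is a different quantity, and we do not improve it.

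The quantitative study of residual finiteness was begun in \cite{BR}. For free groups, Buskin \cite{Bus} proved a linear upper bound, whose constant was improved in \cite{BMM}. The lower bound of Kozma and Thom \cite{KT} is smaller than every power of $n$. Robson \cite{Rob2} separated pairs of positive words by permutation automata with $O(\sqrt n)$ states. Theorem \ref{th1} includes free groups, but most of the work below is caused by commuting generators.

The proof assembles a finite $A$-set from pieces which read parts of $g$. Periodic parts are wound around short cycles (Section \ref{sec3}). Parts which omit a generator are treated by induction. The remaining parts share a common piece, made from congruence quotients, and are sorted into private exits by the words which follow them (Section \ref{sec4}). The hyperplanes of the common piece are large, and a separate construction shrinks them to points before the sorting takes place.

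Several of the tools are borrowed. We use the canonical completion of Haglund and Wise \cite{HW}, and the idea of following a chain of disjoint hyperplanes from \cite{BHP,HP}. Gluing covers along matching subspaces is familiar from \cite{Wilton}, and congruence quotients are used as in \cite{BR,LMP,BK}. The division of a word into periodic parts and parts with rare contexts goes back to Robson's work on separating words \cite{Rob1}.

\section{Preliminaries}

Fix a right-angled Artin group $A$ with generating set $V$, and put $d=|V|$. The symbols $C,c$ denote positive constants which depend only on $A$ and may change from line to line.

Two generators are \emph{independent} if they are distinct and commute, and \emph{dependent} otherwise. A set of generators is \emph{connected} if it is connected under dependence. The generators independent of $u$ generate a subgroup $\lk(u)$.

A \emph{letter} of a word is an occurrence of some $u^{\pm1}$, and $u$ is its \emph{label}. We identify words which differ by interchanging adjacent letters with independent labels. The letters of a word are partially ordered by the transitive closure of the relation ``$e$ precedes $f$ and their labels are dependent'' \cite{Vie}. The \emph{spellings} of the word are the linear extensions of this order, and its \emph{prefixes} are the downward closed subsets. The \emph{support} of a word is its set of labels.

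We write $\up e$ for the set of letters $\ge e$. For $e<f$ in a reduced word, the \emph{interval} $[e,f]$ is a reduced word with connected support, and it occurs consecutively in some spelling. We use three facts.

\begin{itemize}
\item[(W1)] A word is reduced if and only if it has no letters $u^{\pm1},u^{\mp1}$ separated only by letters independent of $u$. The reduced word of an element is unique \cite{Ser}. Thus, if $p$ is the greatest common prefix of reduced words $px$ and $py$, then $x^{-1}y$ is reduced.
\item[(W2)] The letters with a given label form a chain. So if one prefix of a word has at least as many letters of each label as another, it contains the other. Also, an interval whose longest chain has $\ell$ steps has at most $d(\ell+1)$ letters.
\item[(W3)] If $e\le f\le f'$ and $[f,f']$ has the same support as $[e,f']$, then every letter above $e$ is $\ge f$ or $\le f'$. If $[f,f']$ has the support of the whole word, this holds for every letter.
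\end{itemize}

For (W3), a minimal counterexample would cover a letter of $[e,f']$, and so would be comparable with a letter of $[f,f']$. The second assertion is immediate.

\begin{df}
An \emph{$A$-set} is a finite set with a right action of $A$. Reading a spelling of a word from a point gives a \emph{trajectory}, with one step for each letter. The \emph{foot} of a step $x\to xu$ is $x$, and the foot of a step $x\to xu^{-1}$ is $xu^{-1}$. A \emph{gate} with label $u$ is an $\lk(u)$-invariant subset. A step with label $u$ \emph{crosses} this gate if its foot belongs to it.
\end{df}

Changing the spelling moves the foot of a letter with label $u$ only within its $\lk(u)$-orbit. So the gates crossed by a letter do not depend on the spelling.

\begin{lm}\label{glue}
Take a collection of gates in an $A$-set, any two of which are disjoint if their labels are equal or independent. Match them in pairs, two gates with the same label $u$ being matched by an $\lk(u)$-equivariant bijection. Let $\theta_u$ be the resulting involution, extended by the identity. Then $x*u=(x\theta_u)u$ defines an action of $A$.
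\end{lm}

\begin{proof}
If $u,u'$ are independent, then $\theta_u$ commutes with $u'$, $\theta_{u'}$ commutes with $u$, and $\theta_u,\theta_{u'}$ have disjoint supports.
\end{proof}

We call this operation \emph{gluing}. A step which crosses a matched gate, with foot $x$, now finishes where the step with the same letter and foot $x\theta_u$ used to finish. Other steps are unchanged.

\begin{df}
An \emph{end} is a gate $\{x\}$ with label $u$ such that $xu\ne x$. A \emph{network} is an $A$-set with a collection of designated ends. A \emph{passage} for $[e,f]$ from $E$ to $E'$ is a trajectory of $[e,f]$ whose first and last steps cross the designated ends $E$ and $E'$, and whose other steps cross no designated end. A \emph{model} of $[e,f]$ is a network with two distinct ends and such a passage from one to the other. The least size of a model is $\cost[e,f]$.
\end{df}

For an end $\{x\}$ with label $u$, both $x$ and $xu$ are fixed by $\lk(u)$. A loop never crosses an end. Consequently ends with independent labels are disjoint. Moreover, the letters which cross ends in a trajectory form a chain, since two incomparable letters can be spelled consecutively.

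\begin{lm}\label{route}
Glue some pairs of ends of a network, and keep the others as designated ends. Let $e_0<\dots<e_k$ be letters of a reduced word. Suppose that, before gluing, $[e_{i-1},e_i]$ has a passage from $E'_{i-1}$ to $E_i$. Suppose that $E_i$ is glued to $E_i'$ for $0<i<k$, and that $E_0',E_k$ are not glued. Then $[e_0,e_k]$ has a passage from $E_0'$ to $E_k$ after gluing.
\end{lm}

\begin{proof}
The unglued ends remain ends. Spell $[e_0,e_k]$ as $e_0g_1e_1\cdots g_ke_k$. Here $g_i$ consists of the letters strictly between $e_{i-1}$ and $e_i$, followed by the letters above $e_{i-1}$ which are incomparable with $e_i$. The latter are independent of $e_i$, so they are loops at the point from which $E_i$ is crossed. Thus the given passages are followed in turn.
\end{proof}

The next lemma uses the CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $A$. A reduced word labels a geodesic. Its letters are dual to distinct hyperplanes, and comparable letters give disjoint hyperplanes. Crossing hyperplanes have independent labels.

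\begin{lm}\label{cone}
Let $\mathcal F$ be a non-empty finite set of intervals with $n$ letters in total, each beginning with $v$ or $v^{-1}$. Suppose that, whenever distinct members with the same first letter are written $px,py$ with $p$ their greatest common prefix, $x$ is non-empty and no minimal letter of $y$ is independent of all letters of $x$.
\begin{enumerate}
\item There is a network $Y$ of size at most $(n+1)^d$, with distinct ends $E_0$ and $E_w$ $(w\in\mathcal F)$, in which each $w$ has a passage from $E_0$ to $E_w$.
\item For each finite $\lk(v)$-set $W$ there is an action of $A$ on $Y\times W$, projecting to the action on $Y$, such that $E_0\times W$ is a gate isomorphic to $W$. If $w$ has support $V$, then each point of $E_w\times W$ is an end.
\end{enumerate}
\end{lm}

\begin{proof}
Draw the intervals as geodesics whose first edge is the edge between $1$ and $v$. Let $Y$ be the vertex set of their convex hull. The hull meets at most $n$ hyperplanes. A vertex is determined by the last hyperplane of each label which separates it from $1$, so $|Y|\le(n+1)^d$.

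Let each generator $u$ permute every maximal $u$-segment of the hull cyclically. Independent segments through a point span a rectangle in the hull, so this is an action of $A$; it is the canonical completion of \cite{HW}. An edge gives an end if its hyperplane crosses no other hyperplane of the hull.

This is the case for the common first edge, because its letter is the least letter of each interval. Its hyperplane separates the intervals beginning with $v$ from those beginning with $v^{-1}$.

Now consider $px$ and $py$ as in the statement. By (W1), $x$ and $y$ cross different hyperplanes. Suppose that the last hyperplane of $px$ crosses the hyperplane of a letter $y_1$ of $py$. Then $y_1$ lies in $y$. Choose a minimal letter $y_0\le y_1$ of $y$, and any letter $x_0$ of $x$. Some vertex lies beyond the two crossing hyperplanes, and hence beyond both $x_0$ and $y_0$. The endpoints of $p$, $px$ and $py$ lie in the other three quadrants determined by $x_0,y_0$. So $y_0$ is independent of every $x_0$, contrary to the hypothesis. Thus the last edge of each interval gives an end, which no other interval crosses. This proves (1).

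For $y\in Y$, let $V(y)$ consist of the generators independent of $v$ and of all letters of the reduced word of $y$. Put $(y,z)u=(yu,zu)$ if $u\in V(y)$, and $(y,z)u=(yu,z)$ otherwise. If $u\in V(y)$, the hull has no $u$-edge at $y$, because its hyperplane would cross that of the first edge. So the condition $u\in V(y)$ is invariant under $y\mapsto yu$. It is also invariant under $y\mapsto yu'$ when $u'$ is independent of $u$. Hence we have defined an action.

At the foot of $E_0$, all of $\lk(v)$ acts on $W$. At the foot of $E_w$, a generator which is independent of the last letter of $w$ and acts on $W$ would be independent of every letter of $w$. This proves (2).
\end{proof}

For a two-letter interval the hull has three points. With Lemma \ref{route}, this gives
\begin{equation}\label{basic}
\cost[e,g]\le\cost[e,f]+\cost[f,g]\quad(e<f<g),\qquad \cost[e,f]\le3\ell,
\end{equation}
where $\ell$ is the number of steps in a longest chain from $e$ to $f$.

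A finite quotient $Q$ of $A$ \emph{resolves} a reduced word if, in each of its trajectories in the regular $A$-set $Q$, distinct letters with the same label $u$ have feet in distinct $\lk(u)$-orbits.

\begin{lm}\label{resolve}
Let $K\ge2$. For any finite family of reduced words of length at most $m$, some quotient of order at most $(Km)^C$ resolves all but a proportion $1/K$ of the family.
\end{lm}

\begin{proof}
Fix a faithful integral matrix representation of $A$ \cite{HsW}, and let $\rho_u:A\to\lk(u)$ be the standard retraction. For a prime $p$, let $Q_p$ be the image of $A$ under $g\mapsto(g,(\rho_u(g))_{u\in V})$, reduced modulo $p$. Then $|Q_p|\le p^C$.

Let $e<f$ have label $u$, and spell $[e,f]$ consecutively. Their feet differ by a subword $g$ of $[e,f]$. Either $g$ contains a letter labelled $u$, or it is the interior of $[e,f]$ and $e,f$ have opposite signs. In both cases $g\notin\lk(u)$, by (W1). The matrix $g-\rho_u(g)$ is therefore non-zero, and its entries are at most $e^{Cm}$ in absolute value. If the two feet lie in one $\lk(u)$-orbit of $Q_p$, then $p$ divides this matrix. Thus each word is resolved for all but $Cm^3$ primes. Average over the first $CKm^3$ primes.
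\end{proof}

\begin{df}
A \emph{$\pi$-line} is a bi-infinite word $\cdots uuu\cdots$, where $u$ is a non-empty word of length at most $\pi$ with connected support, and $u^2$ is reduced. We write $\tau$ for its shift by one copy of $u$. A \emph{ray} is a non-empty proper upward closed subset of a line.
\end{df}

\begin{lm}\label{lines}
The following hold for $\pi$-lines.
\begin{enumerate}
\item Letters in copies of $u$ at least $d$ apart are comparable. Each ray has the form $u_1^\infty$, where $u_1$ is conjugate to $u$ and has the same number of letters of each label. A prefix of this ray with more than $(j+d)\pi$ letters contains $u_1^j$.
\item Two rays with a common prefix of more than $(2\pi+d+1)\pi$ letters are equal. An equality of rays extends to an isomorphism of their lines.
\item A ray of a line and a ray of the inverse line have no common prefix with more than $(d+1)\pi$ letters.
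\end{enumerate}
\end{lm}

\begin{proof}
(1) For comparability, follow a path of dependent labels through successive copies of $u$. If $R$ is a ray, then $\tau R\subset R$, and $u_1=R-\tau R$ meets every $\tau$-orbit once. So $R=u_1^\infty$. If $R=xR_0$ for a smaller ray $R_0=u_0^\infty$, then $u_1x=xu_0$, which gives the conjugacy. The last assertion follows from the first.

(2) Write the rays as $u_1^\infty$ and $u_2^\infty$. The common prefix contains $u_1^{j}$ and $u_2^{j}$ for $j=\lceil2\pi\rceil$, so the supports agree. Project both rays to a pair of dependent labels in this support, deleting all other letters. By the Fine--Wilf theorem \cite{FW}, periodic sequences with periods $p_1,p_2$ which agree in their first $p_1+p_2$ terms are equal. So all these projections agree, and they determine the rays.

If the rays are equal, choose $a,b\ge1$ such that $u_1^a,u_2^b$ have the same number of letters of one label. Comparing frequencies in the projections, and using connectedness, gives the same for every label. Hence $u_1^a=u_2^b$ by (W2), and the lines are isomorphic.

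(3) Otherwise (1) and (W2) show that $u$ is conjugate to $u^{-1}$. This is impossible because $A$ is bi-orderable \cite{DT}.
\end{proof}

\begin{df}
Let $I$ be an interval, and fix a longest chain $e_0<\dots<e_L$ in it. The integers $0,\dots,L$ are \emph{positions}. A \emph{segment} $J=[s,t]$ of positions has length $\ell(J)=t-s$. Its support and cost are those of $[e_s,e_t]$, with cost $0$ if $s=t$. It is \emph{$\pi$-periodic} if $[e_s,e_t]$ is isomorphic to an interval of a $\pi$-line. We write $\per_\pi(J)$ for the sum of the lengths of the longest $\pi$-periodic initial and final segments of $J$.
\end{df}

The chain $e_s<\dots<e_t$ is a longest chain of $[e_s,e_t]$, so this interval has at most $d(t-s+1)$ letters. Subsegments of periodic segments are periodic. Theorem \ref{th1} will follow from the next statement.

\begin{theorem}\label{th3}
There are $C,\delta>0$ and $0<\eta\le1/2$ such that every interval $I$, with a chosen longest chain of length at most $N$, satisfies
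\[
\cost I\le C\bigl(N^{1-\delta}+\per_{N^\eta}(I)\bigr).
\]
\end{theorem}

The second term is needed: a model of $v^n$ has at least $n$ points, since its first end is crossed only once.

\section{Periodic segments}\label{sec3}

In this section $\pi\ge2$, periodic means $\pi$-periodic, and \emph{small} means bounded by $\pi^C$. Put $M=\lceil(2\pi+2d+2)\pi\rceil$.

\begin{lm}\label{merge}
If two periodic segments overlap in length at least $M$, then their union is periodic.
\end{lm}

\begin{proof}
Let the segments be $[s,t]$ and $[s',t']$, with $s\le s'\le t\le t'$. By Lemma \ref{lines}, the rays $\up e_{s'}$ in their two lines are equal, and $[e_{s'},e_t]$ has the support of the first line. By (W3), both in $I$ and in the first line, the letters above $e_s$ which are not $\ge e_{s'}$ lie in $[e_s,e_t]$. So $\up e_s-\up e_{s'}$ is the same word $x$ in both. Hence $[e_s,e_{t'}]=x[e_{s'},e_{t'}]$ is a prefix of $\up e_s$ in the first line.
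\end{proof}

To wind a periodic segment around a cycle, we need a network which distinguishes its periodic continuation from its actual continuation.

\medskip
\noindent\textbf{Example.} In $\gen{s,t,t'\mid[t,t']}$, consider $(st's^{-1}t'^{-1})^a\,s\,t^b$. After the last $s$, the line continues with $t'$ and the word continues with $t$. In the convex hull of the two continuations, a $t'$-edge is carried along all of $t^b$, so no $t$-edge is an end. The next lemma makes this $t'$ a loop. The line then retraces the $s$-edge and leaves by another route.

\begin{lm}\label{exit}
Let $[s,t]$ be periodic, with line $\mathcal L$ and $t-s\ge M$, and suppose that $[s,t+1]$ is not periodic. Put $f=e_{t-M}$ and $h=e_{t+1}$. There are a small interval $[f,f']$ of $\mathcal L$ and a small network with three distinct ends $E_f,E_{f'},E_h$, in which $[f,f']$ has a passage from $E_f$ to $E_{f'}$, and $[f,h]$ has a passage from $E_f$ to $E_h$.
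\end{lm}

\begin{proof}
Let $U$ be the support of $\mathcal L$. Let $P$ be the greatest common prefix of $[f,h]$ and the ray $\up f$ of $\mathcal L$, and write these words as $PT$ and $PR_1$. The prefix $P$ is small and has more than $M$ letters. By Lemma \ref{merge}, $T$ is non-empty. Every minimal letter of $T$ is dependent on a letter of $P$, hence on a generator in $U$.

In the reduced word $T^{-1}R_1$, let $Z$ consist of the letters of $R_1$ which are above no letter of $T^{-1}$. This is a prefix of $R_1$, and its letters are independent of all letters of $T$. So its support is not $U$, and it has at most $(d+1)\pi$ letters. Choose a small interval $[f,f']=PZR$ of $\mathcal L$ such that $R$ has more than $(2d+2)\pi$ letters.

Put $\alpha=T^{-1}P^{-1}$ and $\beta=T^{-1}R$. Both are reduced, with least letter $h^{-1}$. The greatest letter of $\alpha$ is $f^{-1}$. Since $R$ has support $U$, every maximal letter of $T^{-1}$ is below a letter of $R$, so $f'$ is the greatest letter of $\beta$. The words $P^{-1}$ and $R$ are prefixes of rays of $\mathcal L^{-1}$ and $\mathcal L$. By Lemma \ref{lines}(3), their greatest common prefix has at most $(d+1)\pi$ letters, and both remainders have support $U$. Thus Lemma \ref{cone} applies to $\{\alpha,\beta\}$.

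The passage for $\alpha$, reversed, is the required passage for $[f,h]$. Let $o$ be the starting point of $\alpha$ and $\beta$; it is fixed by all generators independent of $h$. Read $PZR$ from $o\alpha$. The word $P$ retraces $\alpha$ as far as $oT^{-1}$. Each letter of $Z$ fixes $o$ and commutes with $T$, so it is a loop at $oT^{-1}$. Finally $R$ follows $\beta$. This is the passage for $[f,f']$.
\end{proof}

\begin{lm}\label{junction}
In Lemma \ref{exit}, suppose also that $t+1$ lies in a periodic segment $[s',t']$ with line $\mathcal L'$, and that $t-s$ and $t'-t$ exceed a suitable power $\pi^C$. There are small intervals $[f_-,f_+]\ni f$ of $\mathcal L$ and $[h_-,h_+]\ni h$ of $\mathcal L'$, with $f_-\in[e_s,e_t]$ and $h_+\in[e_{s'},e_{t'}]$, and a small network with four distinct ends corresponding to $f_\pm,h_\pm$. In this network each of
\[
[f_-,f_+],\qquad[h_-,h_+],\qquad[f_-,h_+]
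\]
has a passage between the corresponding ends. The last interval is taken in $I$.
\end{lm}

\begin{proof}
Let $X$ be the network of Lemma \ref{exit}. Read $\mathcal L'$ backwards from $h$, beginning by crossing $E_h$. This word has the form $u_1^\infty$, so its trajectory returns to the starting point within $|X|$ copies of $u_1$. In particular it crosses a designated end again. Hence some small interval $[y,h]$ of $\mathcal L'$ has a passage from an end $E$ to $E_h$.

Four rays now leave $X$. They continue $\mathcal L$ backwards from $f$ and forwards from $f'$, and continue $\mathcal L'$ backwards from $y$ and forwards from $h$. Exactly two of them leave through $E$, and these two are different words. If $E=E_h$, this follows from Lemma \ref{lines}(3). Otherwise an equality would extend to an isomorphism of $\mathcal L'$ with $\mathcal L$ or $\mathcal L^{-1}$. Following the two passages back from $E$ would then lead to the same end, whereas exactly one of them leads to $E_h$.

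By Lemma \ref{lines}(2), the greatest common prefix $p$ of these two rays is small. Truncate each ray to a small interval which contains $p$, and in which the letters outside $p$ have the full support of that ray. If $p$ is non-empty, a minimal letter of either remainder is dependent on a letter of $p$, whose label occurs in the other remainder. If $p$ is empty, the first letters have opposite signs. So Lemma \ref{cone} applies to the two intervals.

Glue the end $E_0$ of the resulting network to $E$, and extend the passages by Lemma \ref{route}. The extensions are small. Thus $f_-$ and $h_+$ lie in the two periodic intervals of $I$, by the assumption on their lengths.
\end{proof}

\begin{prop}\label{wind}
There is a constant $\kappa\ge1$ with the following property. Let $\pi\ge2$ and $\Lambda=\pi^\kappa$, and divide a segment $J$ into consecutive segments $J_1,\dots,J_P$. Call a position of $J$ \emph{free} if it lies in no $\pi$-periodic subsegment of $J$ of length at least $\Lambda$. If $J_i$ has a free position, let $J_i'$ be the segment from its first free position to its last. Then $\per_\pi(J_i')\le2\Lambda$, and
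\[
\cost J\le\sum_i\cost J_i'+C\bigl(P+\ell(J)/\pi+\per_\pi(J)\bigr).
\]
\end{prop}

\begin{proof}
The first assertion is immediate. Call a maximal periodic subsegment of $J$ a \emph{repetition} if its length is at least $\Lambda$. By Lemma \ref{merge}, distinct repetitions overlap in length less than $M$. For large $\kappa$, no position lies in three of them.

We claim that, if all but $m$ positions of $[s,t]\subseteq J$ lie in repetitions contained in $[s+1,t-1]$, then
\begin{equation}\label{claim}
\cost[s,t]\le C\bigl(m+(t-s)/\pi\bigr).
\end{equation}
This implies the proposition. Indeed, the segments $J_i'$ leave at most $P+1$ complementary segments, which have no free interior position. Each endpoint of a complementary segment is free or is an endpoint of $J$. The repetitions containing an endpoint of $J$ have total length at most $\per_\pi(J)$. So we can apply \eqref{claim} and \eqref{basic}.

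To prove the claim, list the repetitions contained in $[s+1,t-1]$ in order. If the position just after one of them belongs to the next, join the two by the network of Lemma \ref{junction}. At every other boundary use Lemma \ref{exit} or its mirror image. For the remaining segments use \eqref{basic}, at total cost at most $3m$.

It remains to read the middle of each repetition $R$. Let $\mathcal L$ be its line. The network at the beginning of $R$ has a passage for a small interval $[h_-,h_+]$ of $\mathcal L$, and delivers the word $I$ to the end corresponding to $h_+$. The network at the other boundary has a passage for a small interval $[f_-,f_+]$, and takes up $I$ at $f_-$.

Let $f_-$ lie $a$ copies of the period above $h_+$. Let $b$ be a small integer such that each of the two intervals spans at most $b$ copies. For large $\kappa$ we have $a>2b+d$, and always $a\le C\ell(R)$. The integers $a+j$ with $|j|\le2b+d$ have at most $Cb\log a$ prime divisors altogether. So some prime $p\le C(b\log a)^2$ divides none of them. Write $a=q+r$, where $q\ge0$ is a multiple of $p$ and $2b+d<r<p-2b-d$. By Lemma \ref{lines}(1),
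\[
h_+<\tau^{-q}f_-<\tau^{-q}f_+<\tau^ph_-<\tau^ph_+.
\]
Take models of $[h_+,\tau^{-q}f_-]$ and $[\tau^{-q}f_+,\tau^ph_-]$, of total size at most $Cp\pi$. Glue the first between the ends for $h_+$ and $f_-$, and the second between the ends for $f_+$ and $h_-$.

The displayed chain now describes one circuit through four passages. Since $p$ divides $q$, repeating this circuit leads from $h_+$ to $f_-$, arriving at the end for $f_-$. All the intervals used lie in $[h_+,f_-]$, which is the same word in $\mathcal L$ and in $I$. So Lemma \ref{route} gives a model of $[s,t]$.

The repetition $R$ contributes at most $\pi^C(\log\ell(R))^2$ points. This is at most $C\ell(R)/\pi$ if $\kappa$ is large. The lengths of the repetitions sum to at most $2(t-s)$, which proves \eqref{claim}.
\end{proof}

From now on we fix $\kappa$ and put $\eta=1/(2\kappa)$.

\section{Sharing a finite quotient}\label{sec4}

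Let $I$ be an interval whose support has at least two elements. Call a segment \emph{full} if it has the same support as $I$.

\begin{prop}\label{share}
There are constants $\gamma,\varepsilon>0$ such that the following holds for all large $N$. Put
\[
K=\lfloor N^\varepsilon\rfloor,\qquad\pi=K^\gamma,\qquad\Lambda=\pi^\kappa .
\]
Then $K\le\pi\le N^\eta$. Suppose that the longest chain of $I$ has length $L\le N$. Call a position \emph{clear} if it lies in no $\pi$-periodic segment of length at least $K\Lambda$. There are at most $CN/(K^2\Lambda)$ disjoint segments, called \emph{gaps}, such that:
\begin{enumerate}
\item each endpoint of a gap is clear, or is $0$ or $L$;
\item $\cost I\le CN/K+\sum_J\cost J$, where $J$ runs over the gaps;
\item any $P$ non-overlapping segments of clear positions inside the gaps can be subdivided into a total of at most $C(P+N/K)$ segments, each of which has length at most one or is not full.
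\end{enumerate}
\end{prop}

\begin{proof}
A network for the subgroup generated by the support of $I$ becomes a network for $A$ if the other generators act trivially. So in constructing networks we may assume that the support is $V$. Put $\lambda=\lceil2K\Lambda\rceil$ and $B=K^\beta$. We choose first $\gamma$, then a large integer $\beta$, and then a small $\varepsilon$.

\medskip\noindent\emph{Step 1: marks.}
Fix $v\in V$ and a sequence $v=u_0,u_1,\dots,u_k=v$ which contains every generator, and in which consecutive terms are distinct and dependent. Let $V_i$ be the set of generators independent of $u_0,\dots,u_i$. Thus $V_k=\emptyset$.

For a letter $y$ labelled $v$, put $y_0=y$, let $y_i$ be the least letter labelled $u_i$ above $y_{i-1}$, and put $y^+=y_k$, when these letters exist. The interval $[y,y^+]$ has support $V$. If $y\le e_s$ and $[s,t]$ is a concatenation of $k$ full segments, then $y^+$ exists and $y^+\le e_t$.

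Define \emph{marks} $m_1<m_2<\cdots$ as follows. The first mark is the first clear position. The mark $m_{j+1}$ is the first clear position for which $[m_j,m_{j+1}]$ is a concatenation of $2k+1$ full segments. Any $2k+1$ consecutive full segments of clear positions contain a mark. Hence a segment of clear positions containing $\mu$ marks can be subdivided greedily into at most $C(\mu+1)$ segments as in (3). It suffices, for (3), to leave only $CN/K$ marks in the gaps.

Divide the positions into at most $2N/B$ \emph{blocks}, each having $B$ consecutive positions, except possibly the last. By Lemma \ref{resolve}, a quotient $Q$ of order at most $B^C$ resolves the intervals of all but a proportion $1/K$ of the blocks. Likewise, among the segments $[m_{j-1},m_{j+1}]$ of length at most $2K$, all but a proportion $1/K$ are resolved by a quotient $\Omega$ of order at most $K^C$. Choose $\gamma\ge5$ so that $|\Omega|\le K^{\gamma-4}$.

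Call $m_j$ \emph{good} if:
\begin{itemize}
\item $|m_{j\pm1}-m_j|\le K$, and $\Omega$ resolves $[m_{j-1},m_{j+1}]$;
\item the marks $m_{j\pm(\lambda+1)}$ exist and are within $(\lambda+1)K$ of $m_j$;
\item these marks lie in the block of $m_j$, and $Q$ resolves that block.
\end{itemize}
For every $i$ we have $\sum_j(m_{j+i}-m_j)\le iN$. So the distance conditions exclude at most $CN/K$ marks. The same bound holds for failures of resolution. If $B\ge\lambda K^2$, it also holds for marks near the boundary of a block and for the first and last $\lambda+1$ marks. Thus all but $CN/K$ marks are good.

\medskip\noindent\emph{Step 2: tails and keys.}
For a good mark $m_j$, let $b_j$ be the least letter labelled $v$ with $b_j\ge e_{m_j}$. Write $b_j^{(i)}$ for its $i$-th iterate under $y\mapsto y^+$. Then $b_j^{(2)}\le e_{m_{j+1}}$ and $b_j^{(\lambda)}\le e_{m_{j+\lambda}}$. The \emph{exit tail} and the \emph{exit key} of $m_j$ are the words
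\[
[\,b_j^{(1)},e_{m_{j+\lambda+1}}\,]\qquad\text{and}\qquad[\,b_j^{(1)},b_j^{(\lambda)}\,].
\]
The same construction in $I^{-1}$, with the same marks, defines a letter $a_j\le e_{m_j}$, an \emph{entry tail} and an \emph{entry key}. Distinct good marks give distinct letters $b_j$, and distinct letters $a_j$. Each tail has at most $C\lambda K$ letters.

\emph{Tails with pairwise different keys satisfy the hypothesis of Lemma \ref{cone}.} Indeed, a key is obtained from its tail by applying $y\mapsto y^+$ a fixed number of times to the first letter. So if the key of one tail is a prefix of another tail, the two keys are equal. If they differ, the part of either tail outside the common prefix contains the interval between its last two marks. This interval has support $V$.

\emph{At most $CB/\pi$ good marks of a block have a given exit key, and likewise for entry keys.} It suffices to show that good marks $m_j<m_{j'}$ with $m_{j'}-m_j\le\pi/(2d)$ have different exit keys. Suppose that both have key $w$. Put $y=b_j^{(1)}$ and $y'=b_{j'}^{(1)}$, so that $y<y'$, and write $\up y=u\cdot\up y'$. The word $u$ has support $V$. By (W3), its letters lie below $b_{j'}^{(2)}$, hence in $[e_{m_j},e_{m_{j'+1}}]$. So $u$ has at most $\pi$ letters.

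Both $w$ and $uw$ are prefixes of $\up y$. By (W2), $w$ is a prefix of $uw$, and therefore of a power of $u$. Since $w$ has at least $\lambda-1\ge2\pi$ letters of each label, it contains $u^2$. Thus $u^2$ is reduced, and $w$ is an interval of a $\pi$-line.

On the other hand, let $m_{j+1}\le t\le m_{j+1}+\lceil K\Lambda\rceil$. By (W3), either $e_t\le b_j^{(\lambda)}$ or $e_t\ge b_j^{(\lambda-1)}$. The second alternative gives a chain from $e_{m_j}$ to $e_t$ with at least $\lambda-1>t-m_j$ steps, which is impossible. So all these $e_t$ lie in $w$. This contradicts the fact that $m_{j+1}$ is clear.

\medskip\noindent\emph{Step 3: candidates.}
Call a block \emph{rich} if it has at least $2B/K$ good marks. Its first $B/K$ good marks are its \emph{entries}, and its last $B/K$ good marks are its \emph{exits}.

Let $\Gamma$ be a disjoint union of copies of the regular $A$-set $Q$, with
\[
NK^3/\pi\le|\Gamma|\le2NK^3/\pi .
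\]
For small $\varepsilon$ there are at least $N^{1/2}$ copies. Select each $\lk(v)$-orbit of $\Gamma$ independently with probability $1/B$, and let $\Sigma$ be the union of the selected orbits. We regard $\Sigma$ as a gate with label $v$.

A \emph{candidate} for a rich block is a triple $(x,i,j)$, where $x\in\Gamma$, $m_i$ is an entry and $m_j$ is an exit, with the following property. In the trajectory of $I$ from $x$, the letters $a_i$ and $b_j$ cross $\Sigma$, and no letter strictly between them does.

Since $Q$ resolves the block, a given triple is a candidate with probability at least $B^{-2}(1-1/B)^{dB}\ge cB^{-2}$. The numbers of candidates in the different copies of $Q$ are independent. Each lies in $[0,|Q|B^2]$ and has mean at least $c|Q|/K^2$. By Hoeffding's inequality \cite{Hoe}, the probability that their sum is less than half its mean is at most $\exp(-cN^{1/2}K^{-4}B^{-4})$. For small $\varepsilon$ this is less than $1/(4N)$. Also $|\Sigma|\le2|\Gamma|/B$ with probability at least $1/2$. We can therefore fix $\Sigma$ so that
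\begin{equation}\label{many}
|\Sigma|\le N/B,\qquad\text{and every rich block has at least }cNK/\pi\text{ candidates.}
\end{equation}

\medskip\noindent\emph{Step 4: shrinking the gates.}
Start with the $A$-set $\Gamma\times\Omega$, called the \emph{root}. For $0\le r<k$ and each sequence $(W_0,\dots,W_r)$, where $W_i$ is an $\lk(u_i)$-orbit in $\Omega$, take a copy of $\Sigma\times\Omega$, said to have \emph{level} $r$. In this copy every generator acts as usual on $\Omega$. It acts on $\Sigma$ as in $\Gamma$ if it belongs to $V_r$, and trivially otherwise.

Glue the gate $\Sigma\times W_r$, with label $u_r$, in this copy to the gate $\Sigma\times W_r$ in the copy indexed by $(W_0,\dots,W_{r-1})$, or in the root if $r=0$. We use the identity map. It is equivariant, because on both sides the generators of $\lk(u_r)$ acting on $\Sigma$ are exactly those of $V_r$.

In a copy of level $k-1$, the group $\lk(v)$ acts trivially on $\Sigma$, because $V_k=\emptyset$. Hence each $\{\sigma\}\times W_k$, with $\sigma\in\Sigma$ and $W_k$ an $\lk(v)$-orbit in $\Omega$, is a gate with label $v$. Call these the \emph{last gates}. They will be glued in Step 5. The gates used in a copy of level $r$ have labels $u_r$ and $u_{r+1}$, which are distinct and dependent. So Lemma \ref{glue} applies.

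Let $(x,i,j)$ be a candidate, and put $z_-=e_{m_{i-\lambda-1}}$ and $z_+=e_{m_{j+\lambda+1}}$. By (W3),
\[
[z_-,z_+]=[z_-,a_i]\cdot g\cdot[b_j,z_+],
\]
where $g$ consists of all letters of $I$ which are neither $\le a_i$ nor $\ge b_j$. Read $g$ in the root, starting from the point whose first coordinate is $x$ multiplied by the prefix $\{e:e\le a_i\}$, and whose second coordinate is $1$. The letters of $g$ labelled $v$ lie strictly between $a_i$ and $b_j$, so no glued gate is crossed. The next letter $b_j$ crosses a gate and enters level $0$.

Let $b_j=y_0<\dots<y_k=b_j^{(1)}$ be the chain from Step 1. Spell $[b_j,z_+]$ as $y_0g_1y_1\cdots g_ky_kg_{k+1}$, where for $r\le k$ the word $g_r$ consists of the letters above $y_{r-1}$ which are not $\ge y_r$. It has no letter labelled $u_r$. Its letters labelled $u_{r-1}$ lie between $y_{r-1}$ and $y_r$. As $\Omega$ resolves $[y_0,y_k]$, none of them crosses the gate through which $y_{r-1}$ entered. So $g_r$ is read within level $r-1$, and $y_r$ moves to the next level. Finally $y_k$ crosses a last gate $\{\sigma\}\times W_k$. The word $y_kg_{k+1}$ is the exit tail.

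Call $\sigma$ the \emph{exit address} of the candidate. Reading $[z_-,a_i]$ backwards defines its \emph{entry address} in the same way. The exit address is obtained from the foot of $b_j$ in $\Gamma$ by an element of $\lk(v)$ depending only on $j$. That foot is obtained from $x$ by an element of $A$ depending only on $j$. This has two consequences.
\begin{itemize}
\item The exit $m_j$ and the exit address determine $x$. They then determine $i$, since $a_i$ is the last letter below $b_j$ which crosses $\Sigma$. The corresponding statement holds for entries.
\item The two addresses of a candidate are different, since the feet of $a_i$ and $b_j$ lie in different $\lk(v)$-orbits.
\end{itemize}

\medskip\noindent\emph{Step 5: private ends.}
Choose one candidate for each rich block in turn. We require that chosen tails with the same address have different keys, and that no address is used by more than $\pi$ tails.

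At any stage at most $4N/B$ tails have been chosen. By Steps 2 and 4, each excludes at most $CB/\pi$ candidates of the next block through equality of both address and key. At most $CN/(B\pi)$ addresses are used to capacity, and each of these excludes at most $2B$ candidates. Thus at most $CN/\pi$ candidates are excluded. By \eqref{many}, the choice is possible when $N$ is large.

For each used address $\sigma$, apply Lemma \ref{cone} to its chosen tails, obtaining a network $Y_\sigma$ of size at most $(C\pi\lambda K)^d$. To each last gate $\{\sigma\}\times W_k$, glue the gate $E_0\times W_k$ of a new copy of the $A$-set $Y_\sigma\times W_k$ from Lemma \ref{cone}(2).

Each chosen tail follows its passage in the $Y_\sigma$-coordinate. Its last step crosses an end which no other step of any chosen trajectory crosses. Designate these ends. We obtain a network in which all the chosen intervals $[z_-,z_+]$ have passages, with pairwise distinct ends. Its size is at most
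\[
|\Gamma||\Omega|+C|\Sigma|\,|\Omega|^{k+2}(C\pi\lambda K)^d\le CN/K .
\]
For the first term this follows from the choice of $\gamma$. For the second it follows from \eqref{many} when $\beta$ is large.

Let the gaps be the segments between the chosen intervals, together with the initial and final segments. There are at most $CN/B\le CN/(K^2\Lambda)$ of them, and (1) holds. Gluing models of the gaps to our network gives (2), by Lemma \ref{route}. The gaps contain at most $2B/K$ good marks from each block, and hence at most $CN/K$ marks altogether. This proves (3).
\end{proof}

\section{Proof of Theorems \ref{th3} and \ref{th1}}

\begin{proof}[Proof of Theorem \ref{th3}]
We use induction on the size of the support of $I$, keeping $\eta=1/(2\kappa)$ fixed. If the support has one element, then $I$ is periodic and \eqref{basic} suffices. Suppose that the theorem holds with exponent $\delta'$ for smaller supports. By \eqref{basic} we may assume that $N$ is large. Apply Proposition \ref{share}, and keep its notation.

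First consider the maximal $\pi$-periodic segments of $I$ of length at least $K\Lambda$. By Lemma \ref{merge} there are at most $CN/(K\Lambda)$ of them. By Proposition \ref{share}(1), any of them which meets a gap is contained in it. Subdivide the gaps at their endpoints, and apply Proposition \ref{wind} to each gap, with parameter $\pi$.

No position of one of these periodic segments is free. So the resulting segments $J'$ consist of clear positions. There are at most $CN/(K\Lambda)$ of them, and each has $\per_\pi(J')\le2\Lambda$. A clear endpoint contributes at most $K\Lambda$ to $\per_\pi$ of its gap, and there are at most $CN/(K^2\Lambda)$ gaps. Hence
\begin{equation}\label{first}
\cost I\le\sum_{J'}\cost J'+C\bigl(N/K+\per_\pi(I)\bigr).
\end{equation}

By Proposition \ref{share}(3), the segments $J'$ can be subdivided into at most $CN/K$ segments, each having length at most one or smaller support than $I$. Subdividing further, we may assume that each has length at most $K$. Apply Proposition \ref{wind} to each $J'$ with this subdivision and with parameter $K^\eta\le\pi$. The threshold is now $(K^\eta)^\kappa=K^{1/2}$.

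We obtain at most $CN/K$ segments $J''$, with $\per_{K^\eta}(J'')\le2K^{1/2}$. By induction, or by \eqref{basic} for length one, each costs at most $C(K^{1-\delta'}+K^{1/2})$. Also
\[
\sum_{J'}\per_{K^\eta}(J')\le\sum_{J'}\per_\pi(J')\le CN/K .
\]
It follows that
\[
\sum_{J'}\cost J'\le CN\bigl(K^{-\delta'}+K^{-\eta}\bigr).
\]
Since $K=\lfloor N^\varepsilon\rfloor$ and $\pi\le N^\eta$, this and \eqref{first} prove the theorem with $\delta=\varepsilon\min(\delta',\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
A subgroup containing $\gen S$ contains $g$ if and only if it contains every element of $\gen Sg\gen S$. So we may assume that no minimal or maximal letter of the reduced word $g$ has its label in $S$.

Enlarge $A$ by a generator $z$ which is independent of exactly the members of $S$. The word $I=zgz^{-1}$ is reduced and is an interval. It contains each of $z$ and $z^{-1}$ only once. By Lemma \ref{lines}(1), this gives $\per_\pi(I)\le C\pi$ for all $\pi\ge1$. Theorem \ref{th3}, applied to the enlarged group with $N=|g|+2$, gives a model of size at most $C|g|^{1-\delta}$, after decreasing $\delta$ to at most $1/2$.

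Let $\{x\}$ be its first end. The point $xz$ is fixed by $\lk(z)=\gen S$. The last end is $\{xzgz^{-1}\}$, which is different from the first. So $g$ does not fix $xz$, and the stabilizer of $xz$ in $A$ is the required subgroup. There are finitely many choices of $S$, so the constants can be chosen uniformly.
\end{proof}

\section{Proof of Theorem \ref{th2} and Corollaries \ref{co1}, \ref{co2}}

\begin{proof}[Proof of Theorem \ref{th2}]
The local isometry to a Salvetti complex embeds $G$ in a right-angled Artin group $A$, and increases lengths by at most a constant factor. So it suffices to treat $G=A$, with $H$ represented by a local isometry from a compact complex $Z$ to the Salvetti complex.

The edges of $Z$ with a given label form disjoint paths and cycles. Closing up the paths makes the vertex set of $Z$ an $A$-set, as in the canonical completion \cite{HW}; see also \cite[Lemma 2.8]{BHP}. Since incident edges with independent labels span squares, each $\lk(u)$-orbit consists either entirely of feet of $u$-edges of $Z$, or contains no such foot. Let $A_0\ge H$ be the stabilizer of the base vertex. It has finite index, so it suffices to consider $g\in A_0-H$.

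Let $A'$ be the right-angled Artin group whose generators are the pairs $(u,W)$, with $W$ an $\lk(u)$-orbit of vertices of $Z$. Declare two pairs independent when their first entries are independent. Recording the orbit crossed at each step of a trajectory from the base vertex defines a homomorphism $\psi:A_0\to A'$. It takes a reduced word to a reduced word of the same length, because forgetting the orbits recovers the original word.

Let $S$ consist of the pairs $(u,W)$ for which $W$ consists of feet of $u$-edges of $Z$. Then $\psi(H)\le\gen S$. Conversely, if $\psi(g)\in\gen S$, the trajectory of the reduced word $g$ is a closed path in $Z$, so $g\in H$. Thus $H=\psi^{-1}\gen S$. Apply Theorem \ref{th1} to $\psi(g)$ and $\gen S$ in $A'$, and take the preimage of the resulting subgroup. Its index in $A$ is at most $C[A:A_0]\,|g|^{1-\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co1}]
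Let $G_0\le G$ have finite index and embed in a right-angled Artin group $A$. An element outside $G_0$ is separated from $1$ by $G_0$. An element of $G_0$ of length $n$ in $G$ has length $O(n)$ in $A$. Apply Theorem \ref{th1} with $S=\emptyset$, and intersect the resulting subgroup with $G_0$.

The required virtual embeddings are due to Wise for limit groups and cusped hyperbolic $3$-manifolds \cite{Wise}, to Haglund and Wise for Coxeter groups \cite{HW2}, and to Agol for cocompactly cubulated hyperbolic groups and closed hyperbolic $3$-manifolds \cite{Agol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co2}]
Take $G_0$ to be a finite-index subgroup which is the fundamental group of a compact special cube complex. Its quasiconvex subgroups are convex-cocompact \cite{Hag,SW}. So Theorem \ref{th2} applies in $G_0$, and passing to $G$ changes only the constant.

Hyperbolic limit groups are virtually compact special \cite{Wise}, and their finitely generated subgroups are quasiconvex \cite{Dah}. A closed orientable hyperbolic surface has a cubulation admitting a local isometry to a Salvetti complex \cite{CW}, so in that case $G_0=G$ is allowed.
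\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{BMM} A. Beker, L. Mili\'cevi\'c, R. Mrazovi\'c, A note on the shortest law for the symmetric group, arXiv:2607.08557.

\bibitem{BR} K. Bou-Rabee, Quantifying residual finiteness, J. Algebra 323 (2010), 729--737.

\bibitem{BHP} K. Bou-Rabee, M. F. Hagen, P. Patel, Residual finiteness growths of virtually special groups, Math. Z. 279 (2015), 297--310.

\bibitem{BK} K. Brown, O. Kharlampovich, Quantifying separability in limit groups via representations, arXiv:2303.03644.

\bibitem{Bus} N. V. Buskin, Efficient separability in free groups, Sibirsk. Mat. Zh. 50 (2009), 765--771.

\bibitem{CW} J. Crisp, B. Wiest, Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups, Algebr. Geom. Topol. 4 (2004), 439--472.

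\bibitem{Dah} F. Dahmani, Combination of convergence groups, Geom. Topol. 7 (2003), 933--963.

\bibitem{DT} G. Duchamp, J.-Y. Thibon, Simple orderings for free partially commutative groups, Internat. J. Algebra Comput. 2 (1992), 351--355.

\bibitem{FW} N. J. Fine, H. S. Wilf, Uniqueness theorems for periodic functions, Proc. Amer. Math. Soc. 16 (1965), 109--114.

\bibitem{HP} M. F. Hagen, P. Patel, Quantifying separability in virtually special groups, Pacific J. Math. 284 (2016), 103--120.

\bibitem{Hag} F. Haglund, Finite index subgroups of graph products, Geom. Dedicata 135 (2008), 167--209.

\bibitem{HW} F. Haglund, D. T. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{HW2} F. Haglund, D. T. Wise, Coxeter groups are virtually special, Adv. Math. 224 (2010), 1890--1903.

\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963), 13--30.

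\bibitem{HsW} T. Hsu, D. T. Wise, On linear and residual properties of graph products, Michigan Math. J. 46 (1999), 251--259.

\bibitem{KT} G. Kozma, A. Thom, Divisibility and laws in finite simple groups, Math. Ann. 364 (2016), 79--95.

\bibitem{LMP} L. Louder, D. B. McReynolds, P. Patel, Zariski closures and subgroup separability, Selecta Math. 23 (2017), 2019--2027.

\bibitem{Rob1} J. M. Robson, Separating strings with small automata, Inform. Process. Lett. 30 (1989), 209--214.

\bibitem{Rob2} J. M. Robson, Separating words with machines and groups, RAIRO Inform. Th\'eor. Appl. 30 (1996), 81--86.

\bibitem{SW} M. Sageev, D. T. Wise, Cores for quasiconvex actions, Proc. Amer. Math. Soc. 143 (2015), 2731--2741.

\bibitem{Ser} H. Servatius, Automorphisms of graph groups, J. Algebra 126 (1989), 34--60.

\bibitem{Vie} G. X. Viennot, Heaps of pieces, I: Basic definitions and combinatorial lemmas, Lecture Notes in Math. 1234, Springer, 1986, 321--350.

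\bibitem{Wilton} H. Wilton, Hall's theorem for limit groups, Geom. Funct. Anal. 18 (2008), 271--303.

\bibitem{Wise} D. T. Wise, The Structure of Groups with a Quasiconvex Hierarchy, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}
\end{document}
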